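\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bdd}{\mathrm{b}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\FF}{\mathscr{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Existence and uniqueness of steady gravity currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Benjamin's energy-conserving gravity current exists as an exact solution of the free boundary Euler equations. It is unique among flows whose surface is a graph, and that surface is strictly convex. It is the endpoint of a one-parameter family of gravity currents, all of which we obtain as limits of internal bores. The main step is a sharp a priori bound: the interface of a bore of depression is inclined at less than $60^\circ$. In particular, these bores never overturn.
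\end{abstract}

\maketitle

\section{Introduction}

Suppose that a long horizontal channel is filled with water and then opened at one end. A cavity of air advances along the lid while the water drains out beneath it. To an observer moving with the cavity the flow is a steady front: the water fills the channel upstream, detaches from the lid, and settles to a smaller depth downstream. Flows of this type are called \emph{gravity currents}. The same equations, turned upside down, describe a heavy fluid spreading along the bed beneath a lighter one. In 1940, von K\'arm\'an \cite{karman} argued that if the point of detachment is a stagnation point, then the surface leaves the wall at $60^\circ$. Benjamin \cite{benjamin} showed in 1968 that, when energy is conserved, the cavity must then occupy half of the channel and travel at speed $\frac12\sqrt{gH}$, where $H$ is the height of the channel. He also gave an approximation to its shape. These arguments take for granted that the flow exists, and proving that it does has remained an open problem; see \cite{cww-fronts,cww-extreme}.

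One possible approach is through \emph{bores}, which are fronts on the interface between two moving fluids. Small bores were first constructed by Amick and Turner \cite{amick-turner}. Computations of Dias and Vanden-Broeck \cite{dias} indicate that large bores of elevation overturn, whereas large bores of depression approach a gravity current. Chen, Walsh, and Wheeler \cite{cww-announce,cww-fronts} constructed global curves of both kinds. In \cite{cww-extreme}, which is the closest work to ours, they proved that the elevation bores do overturn when the densities are distinct. For the depression bores they obtained a dichotomy: either the interface overturns, or a subsequence converges to a weak solution of the gravity current problem. They also found the contact angle in the second case. The first case was not excluded for any density ratio, and so the existence of gravity currents was left undecided.

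Here we exclude it for every density ratio. We follow the strategy used by the same authors for anti-plane shear fronts in elasticity \cite{cww-shear}. There, a curve of monotone fronts is continued globally, a maximum principle bounds the gradient so that the parameter is driven to the end of its range, and a conjugate flow analysis prevents the front from splitting. The gradient bound in \cite{cww-shear} comes from a $P$-function, and we know of no counterpart for two fluids. Our replacement is an estimate at the steepest point of the interface. By comparison with the flow in a wedge, the lower fluid must accelerate there at a definite rate. By the Hopf lemma, the upper fluid decelerates. Bernoulli's law allows both only if the inclination is less than $60^\circ$.

\subsection{The model}

We take the channel to be $\R\times(0,1)$ and the interface to be the graph of a Lipschitz function $\eta\colon\R\to(0,1]$. The two layers and the free boundary are
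\[
\Omega_1:=\{0<y<\eta(x)\},\qquad \Omega_2:=\{\eta(x)<y<1\},\qquad \Gamma:=\{y=\eta(x)<1\}.
\]
The flow is described by a bounded Lipschitz function $\psi$ on the closed channel, which in each layer is the stream function weighted by the square root of the density. Write $\psi_i$ for its restriction to $\Omega_i$, and set $q_i:=|\nabla\psi_i|$. In suitable units, the steady irrotational Euler equations are
\begin{equation}\label{problem}
\left\{\begin{aligned}
\Delta\psi&=0&&\text{in }\Omega_1\cup\Omega_2,\\
\psi&=m_1&&\text{on }y=0,\\
\psi&=0&&\text{on }y=\eta(x),\\
\psi&=-m_2&&\text{on }y=1,\\
q_1^2-q_2^2&=Q(y):=2(y_0-y)\quad&&\text{on }\Gamma.
\end{aligned}\right.
\end{equation}
The fluxes $m_1>0$, $m_2\ge0$ and the Bernoulli constant $y_0$ are among the unknowns. We look for solutions with
\begin{equation}\label{limits}
\lim_{x\to-\infty}\eta=b,\qquad\lim_{x\to+\infty}\eta=a,\qquad 0<a<b\le1.
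\end{equation}

\subsection{Bores and gravity currents}

Fix $\alpha\in(0,1)$, and let $C^{2+\alpha}_\bdd$ denote the functions with finite $C^{2+\alpha}$ norm. A solution of \eqref{problem}--\eqref{limits} is called
\begin{itemize}
\item a \emph{bore} if $b<1$, $m_2>0$, $\eta<1$ on $\R$, and $\eta\in C^{2+\alpha}_\bdd(\R)$;
\item a \emph{gravity current} if $b=1$, $m_2=0$, $\{\eta<1\}=(0,\infty)$, and $\eta\in C^{2+\alpha}_\bdd([\delta,\infty))$ for all $\delta>0$.
\end{itemize}
We use the word \emph{front} for either. In a gravity current $\psi_2\equiv0$, and the contact point has been placed at $(0,1)$. For the air cavity, the units of length and velocity are $H$ and $\sqrt{gH}$.

For densities $0<\rho_2\le\rho_1$, the bores of depression in \cite{cww-fronts,cww-extreme} are bores in this sense with
\begin{equation}\label{densities}
a=\frac{\sqrt{\rho_1}}{\sqrt{\rho_1}+\sqrt{\rho_2}}\in[\tfrac12,1).
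\end{equation}
To see this, divide the stream function of \cite{cww-extreme} by $\sqrt{\rho_1}+\sqrt{\rho_2}$ and move the origin to the bed. The value $a=\frac12$ corresponds to the Boussinesq limit $\rho_1=\rho_2$.

\subsection{Main results}

The first theorem classifies gravity currents. Benjamin's flow is the case $a=\frac12$.

\begin{theorem}[Gravity currents]\label{current theorem}
A gravity current with downstream depth $a$ exists if and only if $\frac12\le a<1$. It is then unique, has $m_1=a$ and $y_0=a+\frac12$, and enjoys the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Monotonicity)} On $(0,\infty)$, the function $\eta$ is real analytic and $-\sqrt3<\eta'<0$.
\item \textup{(Contact angle)} If $a>\frac12$ then $\eta'(0+)=0$, while if $a=\frac12$ then $\eta'(0+)=-\sqrt3$.
\item \textup{(Convexity)} If $a=\frac12$, then $\eta''>0$ on $(0,\infty)$.
\end{enumerate}
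\end{theorem}

The second theorem describes the bores from which these flows are built.

\begin{theorem}[Bores of depression]\label{bore theorem}
Let $\frac12\le a<1$.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Existence and uniqueness)} For each $b\in(a,1)$ there is exactly one bore satisfying \eqref{limits}, up to translation.
\item \textup{(No overturning)} This bore obeys
\begin{equation}\label{slope bound}
0<-\arctan\eta'<\frac{\pi(b-a)}{3b-a-1}\le\frac\pi3\qquad\text{on }\R.
\end{equation}
\item \textup{(Limit)} As $b\to1$, suitable translates of these bores converge to the gravity current of depth $a$. The convergence is uniform for $\eta$ and locally uniform for $\psi$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{bore theorem} decides the alternatives in \cite[Theorems 1.2 and 1.3]{cww-extreme} in favor of the gravity current. This includes the Boussinesq bores of elevation, which become bores of depression under $(y,\psi)\mapsto(1-y,-\psi)$. The constant $\pi/3$ in \eqref{slope bound} is optimal: for $a=\frac12$, part (c) and Theorem~\ref{current theorem}(b) force $\sup|\eta'|\to\sqrt3$ as $b\to1$.
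\end{remark}

\begin{remark}
The contact angles in Theorem~\ref{current theorem}(b) were obtained in \cite{cww-extreme}, conditionally on existence. We give a different proof, which is short because the slope bound is sharp. Part (c) is an analogue of the convexity of extreme Stokes waves studied by Plotnikov and Toland \cite{plotnikov-toland}. Our uniqueness statements do not assume monotonicity, but they concern only interfaces that are graphs.
\end{remark}

Section~\ref{prelim section} fixes notation, and Section~\ref{conjugate section} solves the conjugate flow problem. Uniqueness is proved in Section~\ref{uniqueness section} and the slope bound in Section~\ref{slope section}. In Section~\ref{limit section} we show that bores approaching the lid converge to a gravity current, and in Section~\ref{nodal section} we prove convexity. Section~\ref{global section} combines these results with global bifurcation theory.

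\section{Preliminaries}\label{prelim section}

The maximum principle holds for bounded harmonic functions on any open subset of a strip, and we use it in this form without comment. In particular $0<\psi_1<m_1$, and for a bore $-m_2<\psi_2<0$.

For any front, Schauder theory shows that $\psi_i$ is of class $C^{2+\alpha}_\bdd$ up to the boundary, outside any neighborhood of the contact point. By interpolation, $\eta',\eta''\to0$ as $x\to\pm\infty$. If $h\in\{a,b\}$ is the limit of $\eta$ at one end, then taking limits of translates gives
\begin{equation}\label{laminar limits}
\nabla\psi_1\to\Big(0,-\frac{m_1}h\Big),\qquad \nabla\psi_2\to\Big(0,-\frac{m_2}{1-h}\Big)
\end{equation}
at that end, uniformly in $y$. Here and below, terms containing $m_2$ are omitted for gravity currents.

Consider next a bore. By the Hopf lemma, $\psi_y<0$ on the boundary of each layer, and hence also inside. We can therefore write the complex velocity, which is holomorphic in $x+iy$, as
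\begin{equation}\label{complex velocity}
-\psi_y-i\psi_x=q_je^{i\theta_j}\quad\text{in }\overline{\Omega_j},\qquad |\theta_j|<\tfrac\pi2,\qquad j=1,2.
\end{equation}
The angles $\theta_j$ are harmonic, vanish on the walls, and equal $-\arctan\eta'$ on $\Gamma$. Let $\partial_s$ be the arclength derivative along $\Gamma$ in the direction of increasing $x$, and let $\partial_n$ be the upward normal derivative. The Cauchy--Riemann equations and the derivative of the Bernoulli condition read
\begin{equation}\label{CR}
\partial_s\log q_j=\partial_n\theta_j,\qquad q_1\partial_sq_1-q_2\partial_sq_2=\sin\theta_1\qquad\text{on }\Gamma.
\end{equation}

\section{Conjugate flows}\label{conjugate section}

Define the flow force
\[
\FF(x):=\int_0^1(\psi_y^2-\psi_x^2)\,dy+\int_0^{\eta(x)}Q(y)\,dy.
\]
Its value for a laminar flow with interface at height $h$ is
\[
J(h):=\frac{m_1^2}h+\frac{m_2^2}{1-h}+2y_0h-h^2.
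\]
The next result is a convenient form of the classical relations in \cite{benjamin} and \cite[Appendix A]{laget}.

\begin{proposition}[Conjugate flows]\label{conjugate proposition}
Every front satisfies $\FF\equiv J(a)$ and
\begin{equation}\label{factorization}
J(h)-J(a)=\frac{(h-a)^2(h-b)^2}{h(1-h)}.
\end{equation}
Consequently,
\begin{equation}\label{parameters}
m_1=ab,\qquad m_2=(1-a)(1-b),\qquad Q(y)=2a-1+2(b-y).
\end{equation}
A gravity current must have $a\ge\frac12$.
\end{proposition}

\begin{proof}
Where $\eta<1$, harmonicity and the relation $\psi_x=-\eta'\psi_y$ on $\Gamma$ give $\FF'=\eta'(Q-q_1^2+q_2^2)=0$. For a gravity current, we also have $\FF'=0$ on $x<0$, and $\FF$ is continuous at $0$ because $\nabla\psi$ is bounded. Thus $\FF$ is constant, and \eqref{laminar limits} shows that $\FF=J(a)=J(b)$.

In the limit $x\to\pm\infty$, the Bernoulli condition gives $J'(a)=0$ and, for a bore, $J'(b)=0$. The monic quartic polynomial $h(1-h)(J(h)-J(a))$ therefore has double roots at $a$ and $b$. (For a gravity current, one of the two roots at $b=1$ is supplied by the factor $1-h$.) This is \eqref{factorization}. Comparing values at $h=0,1$ and coefficients of $h^3$ yields \eqref{parameters}. Finally, a gravity current has $Q=q_1^2\ge0$ on $\Gamma$, so that $2a-1=Q(1)\ge0$.
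\end{proof}

\begin{corollary}[Range of the interface]\label{range corollary}
Every front has $\eta>a$, and every bore has $\eta<b$.
\end{corollary}

\begin{proof}
Logarithmic differentiation of \eqref{factorization} shows that $J'\le0$ on $(0,a]$ and $J'\ge0$ on $[b,1)$. If $\eta\le a$ somewhere, then $\eta$ attains a minimum $h\le a$. The maximum principle gives
\[
\psi_1>m_1\Big(1-\frac yh\Big)\quad\text{for }0<y<h,\qquad \psi_2\ge-m_2\frac{y-h}{1-h}\quad\text{in }\Omega_2.
\]
At the lowest point of $\Gamma$ we then have $q_2\le m_2/(1-h)$ and, by the Hopf lemma, $q_1>m_1/h$. The Bernoulli condition now says that $J'(h)>0$, which is false. In the same way, a maximum $h\ge b$ of a bore would have $J'(h)<0$.
\end{proof}

\section{Uniqueness and monotonicity}\label{uniqueness section}

We use the sliding method of Berestycki and Nirenberg \cite{bn}. Related comparison arguments for free surface flows appear in the work of Craig and Sternberg \cite{craig-sternberg}.

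\begin{lemma}[Sliding]\label{sliding lemma}
Let $(\psi,\eta)$ and $(\tilde\psi,\tilde\eta)$ be fronts with the same $a$ and $b$. Let $t_0\in\R$, with $t_0\ge0$ if $b=1$. If $\tilde\eta(x)>\eta(x-t_0)$ for some $x$, then $\tilde\eta=\eta(\,\cdot-t_*)$ for some $t_*>t_0$.
\end{lemma}

\begin{proof}
By \eqref{parameters}, the two fronts have the same $m_1$, $m_2$, and $Q$. The function
\[
\delta(t):=\sup_x\big(\tilde\eta(x)-\eta(x-t)\big)\ge0
\]
is continuous and positive at $t_0$. By Corollary~\ref{range corollary} it tends to $0$ as $t\to\infty$. Let $t_*\in(t_0,\infty]$ be its first zero after $t_0$, and choose $t_0<t_n\nearrow t_*$. Then $0<\delta_n:=\delta(t_n)\to0$, and the supremum is attained at some $x_n$. Along a subsequence,
\[
y_n:=\tilde\eta(x_n)=\eta(x_n-t_n)+\delta_n\longrightarrow h\in[a,b].
\]
If $b=1$, then $\eta(x_n-t_n)<1$ implies $x_n>t_n\ge t_1>0$. Hence $h<1$ in all cases.

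We claim that $h\notin\{a,b\}$. Otherwise, by Corollary~\ref{range corollary}, the points $x_n$ and $x_n-t_n$ both escape to the end of the channel where the limiting height is $h$. Extend $\psi$ harmonically across the bed by $\psi(x,-y):=2m_1-\psi(x,y)$, and put
\[
u_n(x,y):=\frac{\psi(x+x_n-t_n,y-\delta_n)-\tilde\psi(x+x_n,y)}{\delta_n}\qquad\text{in }D_n:=\{0<y<\tilde\eta(x+x_n)\}.
\]
This function is bounded and harmonic, and it is nonnegative on $\partial D_n$, hence in $D_n$. Moreover $u_n(0,y_n)=0$, while $u_n(x,0)\to m_1/h$ locally uniformly by \eqref{laminar limits}.

Fix $\varepsilon\in(0,1)$, let $L:=\sqrt{3/\varepsilon}$, and consider the harmonic polynomial
\[
V_n:=(y_n-y)+\tilde\eta'(x_n)x-\varepsilon\big(x^2-(y_n-y)^2\big)
\]
on $D_n\cap\{|x|<L\}$. Since $\tilde\eta'$ and $\tilde\eta''$ vanish at infinity, for large $n$ we have $V_n\le0$ on the top and sides of this set, and $V_n\le h+\varepsilon+o(1)$ on the bottom. Therefore
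\[
u_n\ge\Big(\frac{m_1}{h(h+\varepsilon)}-o(1)\Big)V_n,
\]
with equality at $(0,y_n)$. Let $q_j$ and $\tilde q_j$ be the speeds of the two fronts at the interface points over $x_n-t_n$ and $x_n$, respectively. The interfaces have the same slope at these points, and it tends to $0$. Comparing $y$-derivatives at $(0,y_n)$ and then sending $\varepsilon\to0$ gives the first of the inequalities
\[
\liminf_{n\to\infty}\frac{q_1-\tilde q_1}{\delta_n}\ge\frac{m_1}{h^2},\qquad
\liminf_{n\to\infty}\frac{\tilde q_2-q_2}{\delta_n}\ge\frac{m_2}{(1-h)^2}.
\]
The second is trivial for gravity currents. For bores it follows from the same argument, after applying $(y,\psi)\mapsto(1-y,-\psi)$ and exchanging the two fronts. On the other hand,
\[
(q_1^2-\tilde q_1^2)+(\tilde q_2^2-q_2^2)=Q(y_n-\delta_n)-Q(y_n)=2\delta_n.
\]
Dividing by $\delta_n$ and using \eqref{laminar limits}, we obtain
\[
J''(h)=\frac{2m_1^2}{h^3}+\frac{2m_2^2}{(1-h)^3}-2\le0.
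\]
This contradicts \eqref{factorization} and proves the claim.

As $a<h<b$, both $x_n$ and $x_n-t_n$ are bounded. Thus $t_*$ is finite, and $\tilde\eta\le\eta(\,\cdot-t_*)$ with equality at a point of height $h<1$. If these two interfaces were different, the maximum principle and the Hopf lemma would give $\tilde q_1<q_1$ and $\tilde q_2\ge q_2$ at that point. This is incompatible with the Bernoulli condition.
\end{proof}

\begin{theorem}[Uniqueness]\label{uniqueness theorem}
For given $a$ there is at most one gravity current. For given $a<b<1$ there is at most one bore up to translation, and it has $\eta'<0$.
\end{theorem}

\begin{proof}
Two gravity currents have the same contact point, so neither is a nontrivial translate of the other. Lemma~\ref{sliding lemma} with $t_0=0$ then shows that $\tilde\eta\le\eta$, and by symmetry they are equal. For two bores, the lemma applies as soon as $t_0$ is sufficiently negative. In both cases $\eta$ determines $\psi$.

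Since a bore is not periodic, the lemma with $\tilde\eta=\eta$ and arbitrary $t_0>0$ shows that $\eta$ is nonincreasing. Hence $\theta_1,\theta_2\ge0$. At a zero of $\eta'$ the Hopf lemma would give $\partial_n\theta_1<0<\partial_n\theta_2$, contrary to \eqref{CR}.
\end{proof}

\section{The slope bound}\label{slope section}

Let $(\psi,\eta)$ be a bore. Since $\eta'$ vanishes at infinity, the inclination $-\arctan\eta'$ attains its maximum $\beta\in(0,\frac\pi2)$ at a point $P=(x_*,y_*)\in\Gamma$. Set $d:=b-y_*\in(0,b-a)$. The following lemma involves only the lower layer. It is in the spirit of the hydrodynamic comparison theorems of Lavrentiev and Serrin; see \cite{serrin}.

\begin{lemma}[Acceleration at the steepest point]\label{wedge lemma}
At $P$ we have
\[
\partial_s\log q_1\ge\frac{\beta}{\pi-\beta}\,\frac{\sin\beta}{d}.
\]
\end{lemma}

\begin{proof}
Let $y=\ell(x)$ be the tangent line to $\Gamma$ at $P$. It meets $\{y=b\}$ at a point $A$, whose distance from $P$ is $r_*:=d/\sin\beta$, and it meets the bed at a point $B$. Introduce Cartesian coordinates $(s,\nu)$ centered at $P$, with axes in the directions $(\cos\beta,-\sin\beta)$ and $(-\sin\beta,-\cos\beta)$, and write $r_*+s+i\nu=re^{i\omega}$. Then $(r,\omega)$ are polar coordinates about $A$, and
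\[
W:=\{y<b,\ y<\ell(x)\}=\{0<\omega<\pi-\beta\}.
\]
With $p:=\pi/(\pi-\beta)$, the function $U:=r^p\sin(p\omega)$ is positive and harmonic in the wedge $W$ and vanishes on its boundary. As $0<(p-1)\omega<\beta$ in $W$,
\begin{equation}\label{Ux}
U_x=pr^{p-1}\sin\big((p-1)\omega-\beta\big)<0\qquad\text{in }W.
\end{equation}
Choose $c>0$ so that $c|\nabla U(P)|=q_1(P)$, and consider $u:=\psi_1-cU$ on $D:=\Omega_1\cap W$.

Because the inclination is maximal at $P$, we have $\eta\le\ell$ for $x\le x_*$ and $\eta\ge\ell$ for $x\ge x_*$. Also $\eta<b$. Hence $\partial D$ consists of three pieces:
\begin{itemize}
\item the part of $\Gamma$ to the left of $P$, where $u=-cU\le0$;
\item the segment $PB$, where $u=\psi_1\ge0$;
\item the part of the bed to the left of $B$, where $u=m_1-cU$ is increasing in $x$ by \eqref{Ux}.
\end{itemize}
It follows that any $X\in\partial D$ with $u(X)>0$ lies on the second or third piece, and that $u\ge0$ on the bounded arc of $\partial D$ from $P$ to $X$.

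The curvature of $\Gamma$ vanishes at $P$, so $\partial_s^2\psi_1=0$ there, and by harmonicity $\partial_\nu^2\psi_1=0$ as well. Expanding $\psi_1$ and $U=\im(r_*+s+i\nu)^p$ about $P$, we find
\[
u=\kappa s\nu+o(s^2+\nu^2),\qquad \kappa:=\partial_sq_1(P)-\frac{p-1}{r_*}\,q_1(P).
\]
The lemma asserts that $\kappa\ge0$. Suppose that $\kappa<0$. Then $u>0$ on a short open segment $\gamma_+\subset D$ leaving $P$ in the direction $(s,\nu)=(-1,1)$, and $u<0$ on a similar segment $\gamma_-$ in the direction $(1,1)$.

Let $D_+$ be the component of $\{u>0\}$ containing $\gamma_+$. As $0<u\le m_1$ in $D_+$, the maximum principle provides a point $X\in\partial D_+\cap\partial D$ with $u(X)>0$. Since $D$ is a Lipschitz domain, there is a simple arc in $D_+$ that starts from $P$ along $\gamma_+$ and ends at $X$. Together with the arc of $\partial D$ from $P$ to $X$, it bounds a Jordan domain $D'\subset D$. We have $u\ge0$ on $\partial D'$ and therefore in $D'$. Near $P$, however, $D'$ is the sector of $D$ between $\gamma_+$ and $PB$, and this sector contains the beginning of $\gamma_-$. This contradiction shows that $\kappa\ge0$.
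\end{proof}

\begin{theorem}[Slope bound]\label{slope theorem}
Every bore with $a\ge\frac12$ satisfies \eqref{slope bound}.
\end{theorem}

\begin{proof}
The lower bound is part of Theorem~\ref{uniqueness theorem}. The harmonic function $\theta_2$ is nonconstant and attains its maximum over $\overline{\Omega_2}$ at $P$. By the Hopf lemma $\partial_n\theta_2(P)<0$. From \eqref{CR} we deduce that $\partial_sq_2<0$ at $P$, and then that $q_1\partial_sq_1<\sin\beta$ there. By \eqref{parameters},
\[
q_1(P)^2>Q(y_*)=2a-1+2d>0.
\]
Hence $\partial_s\log q_1<\sin\beta/(2a-1+2d)$ at $P$. Combined with Lemma~\ref{wedge lemma}, this gives
\[
\frac\beta{\pi-\beta}<\frac{d}{2a-1+2d}\le\frac{b-a}{2b-1}\le\frac12.
\]
Solving for $\beta$ yields the upper bounds in \eqref{slope bound}.
\end{proof}

\section{The gravity current limit}\label{limit section}

Throughout this section, $(\psi^n,\eta^n)$ is a sequence of bores with
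\begin{equation}\label{sequence}
\tfrac12\le a_n<b_n<1,\qquad a_n\to a<1,\qquad b_n\to1,\qquad \eta^n(0)=\tfrac12(a_n+b_n).
\end{equation}
The last condition fixes the translation. We write $Q(y)=2a+1-2y$ and $J$ for the functions given by \eqref{parameters} with $b=1$.

\begin{theorem}[Limiting gravity current]\label{limit theorem}
Along a subsequence, $\eta^n\to\eta$ uniformly and $\psi^n\to\psi$ locally uniformly, where $(\psi,\eta)$ is a translate of a gravity current of depth $a$. This gravity current has $|\nabla\psi|\le1$ and the contact angle stated in Theorem~\ref{current theorem}\textup{(b)}. Its free boundary is real analytic and satisfies
\begin{equation}\label{limit slope}
0<-\arctan\eta'\le\frac{\pi(1-a)}{2-a}.
\end{equation}
\end{theorem}

The proof occupies the next three subsections.

\subsection{Compactness}

By Theorem~\ref{slope theorem}, after passing to a subsequence, $\eta^n$ converges locally uniformly to a nonincreasing Lipschitz function $\eta$ with $a\le\eta\le1$ and $\eta(0)=\frac12(1+a)$. In particular
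\[
I:=\{\eta<1\}=(x_0,\infty)\qquad\text{for some }x_0\in[-\infty,0).
\]
The lower layers satisfy a uniform exterior cone condition, so the functions $\psi_1^n$ are uniformly H\"older continuous. Also $|\psi_2^n|\le1-b_n\to0$. Thus $\psi^n\to\psi$ locally uniformly, where $\psi$ is the bounded harmonic function in $\Omega_1=\{0<y<\eta\}$ equal to $a$ on the bed and $0$ on the graph of $\eta$. We extend $\psi$ by zero to all $y>\eta$.

By the maximum principle, the angles $\theta_1^n$ obey the bounds \eqref{slope bound} throughout the lower layer. Since $\psi$ is not constant, Hurwitz's theorem gives
\begin{equation}\label{limit angle}
-\psi_y-i\psi_x=e^{\tau+i\theta}\quad\text{in }\Omega_1,\qquad 0\le\theta\le\frac{\pi(1-a)}{2-a}\le\frac\pi3,
\end{equation}
for a holomorphic function $G=\tau+i\theta$.

\begin{lemma}[Weak formulation]\label{weak lemma}
The limit satisfies $\FF=J(a)$ almost everywhere on $I$. Moreover, for all $\chi\in C_c^\infty(\R\times(0,1))$,
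\begin{equation}\label{weak Bernoulli}
\iint\Big(2\psi_x\psi_y\chi_x+(\psi_y^2-\psi_x^2)\chi_y\Big)\,dx\,dy=\int\chi(x,\eta)\,Q(\eta)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts in each layer shows that every bore satisfies
\begin{equation}\label{energy identity}
\iint\chi|\nabla\psi|^2\,dx\,dy=\frac12\iint\psi^2\Delta\chi\,dx\,dy.
\end{equation}
So does the limit, as one sees by testing $\Delta\psi=0$ against $\chi(\psi-\varepsilon)^+$ and sending $\varepsilon\to0$. Hence $\nabla\psi^n$ is bounded in $L^2_\loc$ and its weighted norms converge to those of $\nabla\psi$. This means that $\psi^n\to\psi$ strongly in $H^1_\loc(\R\times(0,1))$. Over a compact interval $K\subset I$ the interfaces stay away from both walls, and near the walls the convergence is smooth by reflection. The convergence therefore holds in $H^1(K\times(0,1))$, and the first claim follows from Proposition~\ref{conjugate proposition}.

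The vector field $(2\psi_x\psi_y,\psi_y^2-\psi_x^2)$ is divergence free wherever $\psi$ is harmonic, and its upward flux across a level curve of $\psi$ is $|\nabla\psi|^2\,dx$. Thus each bore satisfies \eqref{weak Bernoulli} with its own $Q$, and we can pass to the limit.
\end{proof}

\subsection{Uniform regularity and limiting states}

Let $z=z(w)$ be a conformal map of the strip $\Sigma:=\{-a<\im w<0\}$ onto $\Omega_1$ that preserves the two ends. It extends to a homeomorphism of the closures. The bounded harmonic functions $\psi\circ z$ and $-\im w$ have the same boundary values, so they coincide. Viewing $G$ as a function on $\Sigma$, we conclude that $z'=e^{-G}$. We write $\phi:=\re w$ and $y(\phi):=\im z(\phi)$.

By \eqref{limit angle}, $\im G$ is bounded and $|e^{\pm G}|\le2\re e^{\pm G}$. When transplanted to the unit disc, $G$ therefore lies in the Hardy space $\mathcal H^2$ and $e^{\pm G}$ in $\mathcal H^1$. All three are then Poisson integrals of their boundary values; see \cite{duren}. In particular, $e^{\pm G(\phi-i\varepsilon)}\to e^{\pm G(\phi)}$ in $L^1_\loc(\R)$ as $\varepsilon\searrow0$. It follows that $z$ is locally absolutely continuous on $\R$, with $z'=e^{-G}$ almost everywhere.

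\begin{lemma}[Uniform regularity]\label{regularity lemma}
The function $\eta$ is real analytic on $I$, and each of its derivatives is bounded on $\{\eta\le1-\delta\}$ for every $\delta>0$. The condition $q_1^2=Q$ holds classically on $\Gamma$.
\end{lemma}

\begin{proof}
Apply the divergence theorem to the left side of \eqref{weak Bernoulli} on $\{\psi>\varepsilon\}$. On the level curve $\psi=\varepsilon$ we have $|\nabla\psi|^2\,dx=\re e^{G}\,d\phi$. Sending $\varepsilon\to0$, and changing variables on the right side, we obtain
\[
\int\chi(z(\phi))\,e^{\tau}\cos\theta\,d\phi=\int\chi(z(\phi))\,Q(y(\phi))\,e^{-\tau}\cos\theta\,d\phi.
\]
Since $\chi$ is arbitrary and $\cos\theta\ge\frac12$, almost everywhere on $\{y(\phi)<1\}$ we have
\begin{equation}\label{boundary system}
\tau=\tfrac12\log Q(y),\qquad y'=-e^{-\tau}\sin\theta.
\end{equation}
Where $y\le1-\delta$ we have $2\delta\le Q(y)\le1$. So on this set $y$, and hence $\tau$, is uniformly Lipschitz in $\phi$.

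Suppose that the boundary values of $\tau$ are $C^{k+\alpha}$ on an interval. Multiply them by a cutoff function, and let $G_0$ be the Schwarz integral of the product in the lower half-plane. By Privalov's theorem, $G_0$ is $C^{k+\alpha}$ up to the boundary. The difference $G-G_0$ has bounded imaginary part, and its real part vanishes on a smaller interval. It thus extends across that interval by reflection, with bounds on all derivatives. Hence $G$ is $C^{k+\alpha}$ there, and \eqref{boundary system} shows that $y$ and $\tau$ are $C^{k+1+\alpha}$. The estimates do not depend on the position of the interval. By induction, all derivatives of $z$ are bounded on $\{y(\phi)\le1-\delta\}$. Since $\re z'\ge\frac12$ there, the same is true of $\eta$.

The Bernoulli condition is now the first equation in \eqref{boundary system}. As $Q$ is analytic and positive on $\Gamma$, analyticity of the smooth curve $\Gamma$ follows from \cite{kn}.
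\end{proof}

Conjugate flows now prevent the front from splitting.

\begin{lemma}[Limiting states]\label{states lemma}
We have $\eta\to a$ as $x\to+\infty$, and $x_0>-\infty$.
\end{lemma}

\begin{proof}
Let $h$ be the limit of $\eta$ at either end, and suppose that $h<1$. By Lemma~\ref{regularity lemma}, \eqref{laminar limits} holds at that end, so $\FF\to J(h)$. Lemma~\ref{weak lemma} then gives
\[
0=J(h)-J(a)=\frac{(h-a)^2(1-h)}h,
\]
that is, $h=a$. Since $\eta$ is nonincreasing and $a<\eta(0)<1$, its limits are $a$ at $+\infty$ and $1$ at $-\infty$.

Suppose that $I=\R$. Then \eqref{weak Bernoulli} holds for all $\chi\in C_c^\infty(\R\times(0,2))$, because such a function can be cut off above the graph of $\eta$ without changing either side. As $k\to\infty$, the translates $\psi(x-k,y)$ converge locally uniformly to $a(1-y)^+$. By \eqref{energy identity} they also converge in $H^1_\loc(\R\times(0,2))$. In the limit, \eqref{weak Bernoulli} becomes
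\[
a^2\int\chi(x,1)\,dx=(2a-1)\int\chi(x,1)\,dx.
\]
This is impossible for $a<1$.
\end{proof}

The functions $\eta^n$ are monotone, and we now know that their limits at $\pm\infty$ converge to those of $\eta$. The convergence $\eta^n\to\eta$ is therefore uniform. From here on we translate the limit so that $x_0=0$, and normalize the conformal map by $z(0)=i$.

\subsection{The contact point}

The map $\zeta=(e^{\pi w/a}-1)^{1/2}$ takes $\Sigma$ onto the fourth quadrant. The lid and the bed correspond to the negative imaginary axis, with $\zeta=-i$ the image of $x=-\infty$. The free boundary corresponds to $\zeta=t>0$, where
\[
\phi=\frac a\pi\log(1+t^2).
\]
We now regard $G$ as a function of $\zeta$. Since $\theta=0$ on the walls, $G$ extends to the lower half-plane by $G(-\bar\zeta)=\overline{G(\zeta)}$. The singularity at $-i$ is removable because $\theta$ is bounded. The extension again lies in $\mathcal H^2$ when transplanted to the disc, so $\tau$ is the Poisson integral of its boundary values. These are even in $t$ and, by \eqref{boundary system}, nonpositive. Hence $|\nabla\psi|=e^\tau\le1$, and $(\psi,\eta)$ is a gravity current. In view of \eqref{limit angle}, the next lemma completes the proof of Theorem~\ref{limit theorem}.

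\begin{lemma}[Contact angle]
We have $\theta(t)>0$ for all $t>0$. As $t\searrow0$, $\theta(t)$ tends to $0$ if $a>\frac12$ and to $\frac\pi3$ if $a=\frac12$.
\end{lemma}

\begin{proof}
From \eqref{boundary system} we get $\partial_\phi e^{3\tau}=3\sin\theta$. Thus
\begin{equation}\label{g definition}
e^{3\tau}=(2a-1)^{3/2}+3\int_0^{\phi}\sin\theta\,d\tilde\phi,\qquad
g(t):=t\tau'(t)=\frac{2a}\pi\,\frac{t^2}{1+t^2}\,e^{-3\tau}\sin\theta\ge0.
\end{equation}
The formula for the conjugate function and an integration by parts give an equation of Nekrasov type,
\begin{equation}\label{Nekrasov}
\theta(t)=\frac1\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{2t\,\tau(r)}{r^2-t^2}\,dr
=\frac1\pi\int_0^\infty\log\Big|\frac{r+1}{r-1}\Big|\,g(tr)\,\frac{dr}r.
\end{equation}
There are no boundary terms, since $\tau$ is monotone, integrable near $0$, and bounded near $\infty$. The kernel on the right is positive and has total mass $\pi/2$. As $g\not\equiv0$, we conclude that $\theta>0$. If $a>\frac12$, then $g$ is bounded and $g(0+)=0$, so $\theta(0+)=0$ by dominated convergence.

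Now let $a=\frac12$. Then $e^{3\tau(t)}\le3\phi\le t^2$, and the Poisson formula gives $\tau(-i\sigma)\le\frac23\log\sigma$ for $\sigma>0$. The Schwarz formula for $G$ in terms of its imaginary part reads
\[
\tau(-i\sigma)-\tau(-i)=-\frac2\pi\int_0^\infty\theta(t)\Big(\frac t{t^2+\sigma^2}-\frac t{t^2+1}\Big)dt.
\]
The expression in parentheses has integral $-\log\sigma$. Hence, for $0<\sigma<1$,
\[
\frac2\pi\int_0^\infty\Big(\frac\pi3-\theta(t)\Big)\Big(\frac t{t^2+\sigma^2}-\frac t{t^2+1}\Big)dt
=\tau(-i\sigma)-\tfrac23\log\sigma-\tau(-i)\le-\tau(-i).
\]
The integrand is nonnegative by \eqref{limit angle}. Sending $\sigma\to0$, monotone convergence yields
\begin{equation}\label{Dini}
\int_0^1\Big(\frac\pi3-\theta(t)\Big)\frac{dt}t<\infty.
\end{equation}
Inserting this in \eqref{g definition}, we find that, as $t\to0$,
\[
e^{3\tau}=\frac{3a}\pi\sin\Big(\frac\pi3\Big)t^2\,(1+o(1)),\qquad g(t)=\Big(\frac23+o(1)\Big)\frac{\sin\theta(t)}{\sin(\pi/3)}.
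\]
So $g$ is bounded on $(0,\infty)$. By \eqref{Dini}, $g(t\,\cdot)\to\frac23$ in $L^1_\loc(0,\infty)$ as $t\to0$. It follows from \eqref{Nekrasov} that $\theta(0+)=\frac\pi2\cdot\frac23=\frac\pi3$.
\end{proof}

\section{Nodal pattern and convexity}\label{nodal section}

Let $(\psi,\eta)$ be a gravity current given by Theorem~\ref{limit theorem} with $a=\frac12$, so that $Q=2(1-y)$. The conditions on $\Gamma$ are invariant under horizontal translation and under a scaling about any point $(c,1)$ of the lid. These symmetries generate the harmonic functions
\[
v:=-\psi_x,\qquad Z:=(x-c)\psi_x+(y-1)\psi_y-\tfrac32\psi.
\]
We have $0<v\le1$ on $\Omega_1\cup\Gamma$, and $\iint v\,dx\,dy\le\frac12$. The function $v$ vanishes on both walls, with $v_y\ne0$ there by the Hopf lemma. On the lid $Z=0$. On the bed $Z=q_1-\frac34$, which increases strictly from $-\frac14$ to $\frac14$ because $\partial_xq_1=v_y>0$. Thus $Z$ has exactly one zero $X_0$ on the bed.

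Set $\Pi:=\frac12(|\nabla\psi|^2-Q)$. A direct calculation gives
\[
\nabla\psi\cdot\nabla v=-\Pi_x,\qquad \nabla\psi\cdot\nabla Z=(x-c)\Pi_x+(y-1)\Pi_y-\Pi.
\]
On $\Gamma$ we have $\Pi=\psi=0$, and hence $\nabla\Pi=\mu\nabla\psi$ for a smooth function $\mu$. So $v$ and $Z$ satisfy the same Robin condition:
\begin{equation}\label{Robin}
\nabla\psi\cdot\nabla v=\mu v,\qquad\nabla\psi\cdot\nabla Z=\mu Z\qquad\text{on }\Gamma.
\end{equation}

\begin{lemma}[Nodal domains]\label{nodal lemma}
For every $c\in\R$, the sets $\{Z>0\}$ and $\{Z<0\}$ in $\Omega_1$ are connected, and their closures meet the bed.
\end{lemma}

\begin{proof}
Each of the two half-lines into which $X_0$ divides the bed is adjacent to a single component of $\{Z\ne0\}$. Suppose that there were a third component $D$. Its closure then meets the bed at most at $X_0$.

The quotient $R:=Z/v$ is smooth up to $\Gamma$ and up to the lid, away from the contact point. Hence the function $f$ equal to $R$ on $D$ and to $0$ on $\Omega_1\setminus D$ is locally Lipschitz on $\overline{\Omega_1}\setminus\{X_0,(0,1)\}$, and it vanishes near every point of the bed other than $X_0$. The field $v^2\nabla R=v\nabla Z-Z\nabla v$ is divergence free. Its normal component vanishes on the lid and, by \eqref{Robin}, on $\Gamma$. Let $\chi$ be a compactly supported Lipschitz function vanishing near $X_0$ and $(0,1)$. Testing against $\chi^2f$ and using the Cauchy--Schwarz inequality gives
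\[
\iint_D\chi^2v^2|\nabla R|^2\le4\iint_DZ^2|\nabla\chi|^2.
\]
For large $L$, let $\chi$ decrease linearly from $1$ to $0$ on $L<|x|<2L$, and logarithmically from $1$ to $0$ between distances $L^{-1}$ and $L^{-2}$ from the two exceptional points. Since $|Z|\le C(1+|x|v)$, the right side is at most
\[
C\Big(\frac1L+\iint_{|x|>L}v^2+\frac1{\log L}\Big),
\]
which tends to $0$ as $L\to\infty$. Thus $Z$ is a constant multiple of $v$ in $D$, and by analyticity in all of $\Omega_1$. This is absurd, as $v$ vanishes on the bed and $Z$ does not.
\end{proof}

\begin{theorem}[Convexity]\label{convexity theorem}
We have $\eta''>0$ on $(0,\infty)$.
\end{theorem}

\begin{proof}
Since $\eta'(0+)=-\sqrt3$ and $\eta'\to0$ at $+\infty$, it is enough to show that $\eta''$ has no zeros. Suppose that $\eta''(x_*)=0$, and let $P:=(x_*,\eta(x_*))$. As $\eta'(x_*)<0$, we can choose $c$ so that the tangent line at $P$ passes through $(c,1)$. On $\Gamma$,
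\[
Z=\big(\eta-1-(x-c)\eta'\big)\psi_y,
\]
so $Z$ and its tangential derivative vanish at $P$. By \eqref{Robin}, so does its normal derivative.

Because $\Gamma$ is analytic, $Z$ extends harmonically to a neighborhood of $P$. The leading term of its Taylor series there has some degree $k\ge2$, and by \eqref{Robin} this term has zero normal derivative along the tangent line. In polar coordinates at $P$, with $0<\omega<\pi$ on the fluid side of that line,
\[
Z=Cr^k\cos(k\omega)+O(r^{k+1}),\qquad C\ne0.
\]
Thus $Z$ has alternating signs on three short segments leaving $P$ at the angles $\frac\pi{4k}$, $\frac\pi k$, and $\frac{7\pi}{4k}$. By Lemma~\ref{nodal lemma}, the first and third can be joined to form a Jordan curve in $\Omega_1\cup\{P\}$, on which $Z$ has one strict sign except at $P$. The interior of this curve lies in $\Omega_1$, so it contains the beginning of the second segment. It then contains the whole nodal domain of the opposite sign, whose closure therefore misses the bed. This contradicts Lemma~\ref{nodal lemma}.
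\end{proof}

\section{Global continuation}\label{global section}

\subsection{The curve of bores}

It remains to produce sequences as in \eqref{sequence}. For this we use the following global bifurcation theorem of Chen, Walsh, and Wheeler, restated by means of \eqref{densities}.

\begin{theorem}[Global curve]\label{CWW theorem}
For each $a\in[\frac12,1)$ there is a curve $(\psi(s),\eta(s))$, $0<s<\infty$, of bores with downstream height $a$. The upstream height $b(s)\in(a,1)$ is continuous and tends to $a$ as $s\to0$. Moreover,
\[
\limsup_{s\to\infty}b(s)=1\qquad\text{or}\qquad\limsup_{s\to\infty}\|\partial_x\eta(s)\|_{L^\infty}=\infty.
\]
\end{theorem}

For $a>\frac12$ this is proved in \cite{cww-fronts}; see also the statements in \cite[Theorems 1.1 and 1.2(b)]{cww-announce}. For $a=\frac12$ the curve is the one in \cite[Theorems 1.2 and 1.3(b)]{cww-extreme}. We need the latter case only for the existence of Boussinesq bores in Theorem~\ref{bore theorem}. The proof of Theorem~\ref{current theorem} does not use it.

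\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{bore theorem}]
Theorem~\ref{slope theorem} gives (b) and eliminates the second alternative in Theorem~\ref{CWW theorem}. By continuity, $b(s)$ then takes every value in $(a,1)$. Together with Theorem~\ref{uniqueness theorem}, this proves (a).

For (c), normalize the bores by $\eta(0)=\frac12(a+b)$. By Theorem~\ref{limit theorem}, every sequence with $b\to1$ has a subsequence converging to a translate of a gravity current of depth $a$. That gravity current is unique by Theorem~\ref{uniqueness theorem}. Since it is strictly decreasing where $\eta<1$, the translation is determined by $\eta(0)=\frac12(1+a)$. Hence the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{current theorem}]
Proposition~\ref{conjugate proposition} shows that $a\ge\frac12$ is necessary and determines $m_1$ and $y_0$. Uniqueness is Theorem~\ref{uniqueness theorem}. Given $a\in[\frac12,1)$, choose $\frac12<a_n<b_n<1$ with $a_n\to a$ and $b_n\to1$. Theorem~\ref{bore theorem}(a) supplies bores satisfying \eqref{sequence}. Theorem~\ref{limit theorem} then yields a gravity current of depth $a$ that satisfies (b), and whose free boundary is analytic with $\eta'<0$. Part (c) is Theorem~\ref{convexity theorem}. Finally, the strict inequality $\eta'>-\sqrt3$ in (a) follows from \eqref{limit slope} when $a>\frac12$, and from (b) and (c) when $a=\frac12$.
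\end{proof}

\begin{thebibliography}{99}

\bibitem{amick-turner}
{\sc C.~J. Amick and R.~E.~L. Turner}, {\em Small internal waves in two-fluid systems}, Arch. Ration. Mech. Anal., 108 (1989), pp.~111--139.

\bibitem{benjamin}
{\sc T.~B. Benjamin}, {\em Gravity currents and related phenomena}, J. Fluid Mech., 31 (1968), pp.~209--248.

\bibitem{bn}
{\sc H.~Berestycki and L.~Nirenberg}, {\em On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat., 22 (1991), pp.~1--37.

\bibitem{cww-announce}
{\sc R.~M. Chen, S.~Walsh, and M.~H. Wheeler}, {\em Large-amplitude internal fronts in two-fluid systems}, C. R. Math. Acad. Sci. Paris, 358 (2020); arXiv:2007.16055.

\bibitem{cww-shear}
{\sc R.~M. Chen, S.~Walsh, and M.~H. Wheeler}, {\em Global bifurcation of anti-plane shear fronts}, J. Nonlinear Sci., 31 (2021); arXiv:2008.09453.

\bibitem{cww-fronts}
{\sc R.~M. Chen, S.~Walsh, and M.~H. Wheeler}, {\em Global bifurcation for monotone fronts of elliptic equations}, J. Eur. Math. Soc.; arXiv:2005.00651.

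\bibitem{cww-extreme}
{\sc R.~M. Chen, S.~Walsh, and M.~H. Wheeler}, {\em Extreme internal waves: gravity currents and overturning fronts}, preprint (2025), arXiv:2511.05329.

\bibitem{craig-sternberg}
{\sc W.~Craig and P.~Sternberg}, {\em Symmetry of free-surface flows}, Arch. Ration. Mech. Anal., 118 (1992), pp.~1--36.

\bibitem{dias}
{\sc F.~Dias and J.-M. Vanden-Broeck}, {\em On internal fronts}, J. Fluid Mech., 479 (2003), pp.~145--154.

\bibitem{duren}
{\sc P.~L. Duren}, {\em Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem{karman}
{\sc T.~von K\'arm\'an}, {\em The engineer grapples with nonlinear problems}, Bull. Amer. Math. Soc., 46 (1940), pp.~615--683.

\bibitem{kn}
{\sc D.~Kinderlehrer and L.~Nirenberg}, {\em Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4), 4 (1977), pp.~373--391.

\bibitem{laget}
{\sc O.~Laget and F.~Dias}, {\em Numerical computation of capillary-gravity interfacial solitary waves}, J. Fluid Mech., 349 (1997), pp.~221--251.

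\bibitem{plotnikov-toland}
{\sc P.~I. Plotnikov and J.~F. Toland}, {\em Convexity of Stokes waves of extreme form}, Arch. Ration. Mech. Anal., 171 (2004), pp.~349--416.

\bibitem{serrin}
{\sc J.~Serrin}, {\em Two hydrodynamic comparison theorems}, J. Rational Mech. Anal., 1 (1952), pp.~563--572.

\end{thebibliography}

\end{document}
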